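\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\HH}{\mathbb H^{n+1}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\bA}{\mathbf A}\newcommand{\bB}{\mathbf B}
\newcommand{\bF}{\mathbf F}\newcommand{\bG}{\mathbf G}
\newcommand{\bK}{\mathbf K}\newcommand{\bL}{\mathbf L}
\newcommand{\bM}{\mathbf M}\newcommand{\bN}{\mathbf N}
\newcommand{\bQ}{\mathbf Q}\newcommand{\bZ}{\mathbf Z}
\newcommand{\cE}{\mathcal E}\newcommand{\cP}{\mathcal P}
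\newcommand{\E}{\mathbb E}
\newcommand{\jt}{\langle\tau\rangle}
\DeclareMathOperator{\Ree}{Re}
\DeclareMathOperator{\Imm}{Im}
\title{Reality of the leading resonances on all covers of a convex cocompact hyperbolic manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
We study the resonances of the finite covers of a convex cocompact hyperbolic manifold $\Gamma\backslash\HH$ near the critical exponent $\delta$, where $\delta$ is not required to exceed $n/2$. We prove that there is $\eps>0$ such that, on every finite cover, all resonances with $\Ree s>\delta-\eps$ are real and are simple poles of the resolvent. The distance of the $j$th resonance to $\delta$ is comparable to the $j$th Laplace eigenvalue of the Schreier graph of the cover. For $\delta\le n/2$, reality was known for abelian covers of surfaces. We deduce a lattice point count of Lax--Phillips type which is uniform over all covers. The proof reduces the twisted Poincar\'e series to a Hermitian operator function with positive derivative. This reduction uses the symmetry $d(o,go)=d(o,g^{-1}o)$ and the Dirichlet form of a random walk, and it is valid in every CAT$(-1)$ space.
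\end{abstract}

\noindent\textbf{Keywords:} resonances, convex cocompact groups, Poincar\'e series, Schreier graphs, resolvent estimates, lattice point counting

\medskip
\noindent\textbf{2020 Mathematics Subject Classification.} Primary 58J50, 37C30; Secondary 20F67, 37D40, 47A56.

\tableofcontents

\section{Introduction}

\subsection{The resolvent and its resonances}

Let $X=\Gamma\backslash\HH$ be a non-elementary convex cocompact hyperbolic manifold of infinite volume, and let $\delta\in(0,n)$ be the critical exponent of $\Gamma$. The resolvent
\[
 R_X(s)=\big(\Delta_X-s(n-s)\big)^{-1}\colon C_c^\infty(X)\to C^\infty(X)
\]
continues meromorphically from $\Ree s>n$ to the complex plane, with polar parts of finite rank \cite{MM,GZ}. Its poles are the \emph{resonances}. The multiplicity of a simple pole is the rank of the residue. There are no resonances with $\Ree s>\delta$, and those just to the left of $\delta$ govern the growth of the orbits of $\Gamma$.

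A subgroup $\Gamma'$ of finite index defines a cover $X'=\Gamma'\backslash\HH$ with the same exponent $\delta$. Such a cover can have arbitrarily many resonances in a given neighbourhood of $\delta$ \cite{JNS}. If $\delta>n/2$, their structure is classical. A resonance with $\Ree s>n/2$ corresponds to an $L^2$ eigenvalue $s(n-s)$ of a selfadjoint operator. It is therefore real, it is a simple pole, and it obeys a min--max principle. The counting theorem of Lax and Phillips \cite{LP} rests on these facts.

If $\delta\le n/2$, the Laplacian has no $L^2$ eigenvalues. The resonances are then usually studied through transfer operators, which are not selfadjoint, and a cluster of resonances could split into complex conjugate pairs or form Jordan blocks. We ask whether this happens near $\delta$. Jakobson, Naud and Soares \cite{JNS} showed that the resonances near $\delta$ are real for abelian covers of surfaces, and pointed out that this is not obvious when $\delta\le1/2$. Their argument decomposes the cover into characters and follows one simple zero for each character, so it does not apply to other covers. We answer the question for all covers and in all dimensions.

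\subsection{Assumption and main results}

Part of the argument does not need constant curvature, so we fix a more general setting.

\begin{assumption}[Convex cocompact action]\label{ass}
The space $Y$ is a proper CAT$(-1)$ space, and $\Gamma$ is a discrete, torsion-free, non-elementary, convex cocompact group of isometries of $Y$, with critical exponent $\delta$.
\end{assumption}

We fix $o\in Y$ and a finite symmetric generating set $S$ of $\Gamma$. We write $|x|=d(o,x)$ and identify $g\in\Gamma$ with the point $go$. For a unitary representation $U$ of $\Gamma$ on a Hilbert space $V$, we set
\[
 \Delta_U=\sum_{a\in S}\big(I-U(a)\big),\qquad
 \bG(s;x,y)=\sum_{g\in\Gamma}e^{-s\,d(x,gy)}\,U(g),\qquad
 \bG(s)=\bG(s;o,o).
\]
The series converge for $\Ree s>\delta$. If $\dim V<\infty$, we denote the eigenvalues of $\Delta_U$ by $0\le\lambda_0\le\lambda_1\le\cdots$, with multiplicity. For $V=\ell^2(\Gamma/\Gamma')$, the operator $\Delta_U$ is the Laplacian of the Schreier graph of $\Gamma'$, and $0=\lambda_0<\lambda_1$.

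\begin{theorem}[Reality of the leading resonances]\label{thm:main}
Let $X=\Gamma\backslash\HH$ be as above. There are $\eps>0$ and $C\ge1$ such that the following holds for every subgroup $\Gamma'$ of finite index $N$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item Every resonance of $X'$ with $\Ree s>\delta-\eps$ is real and is a simple pole of $R_{X'}$.
\item List these resonances with multiplicity as $\delta=s_0>s_1\ge\dots\ge s_{m-1}$. Then $m\le N$, and
\begin{equation}\label{eq:compare}
 C^{-1}\lambda_j\le\delta-s_j\le C\lambda_j\quad(j<m),
 \qquad\qquad \lambda_j\ge\eps/C\quad(j\ge m).
\end{equation}
\end{enumerate}
If $\delta\in n/2-\{1,2,\dots\}$, which requires $n\ge3$, then $s_0=\delta$ is kept in the list although it is not a pole.
\end{theorem}

The exception in the last sentence is already present for $X$ itself, see \cite{GN}. The main ingredient of Theorem~\ref{thm:main} is a statement about Poincar\'e series.

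\begin{theorem}[The Poincar\'e series near the critical exponent]\label{thm:disc}
Under Assumption~\ref{ass} there are $\eps_0>0$ and $C\ge1$ with the following properties. Let $\mathbb D=\{|s-\delta|<\eps_0\}$. For every unitary representation $U$, the function $\bG$ extends holomorphically to $\mathbb D\setminus(-\infty,\delta]$, and
\begin{equation}\label{eq:res}
 \|\bG(s)\|\le\frac C{|\Imm s|},\qquad s\in\mathbb D\setminus\mathbb R .
\end{equation}
If $\dim V<\infty$, then $\bG$ is meromorphic in $\mathbb D$. Its poles are real and simple, and their residues are positive semidefinite. For $0<\eps\le\eps_0$, list the poles in $(\delta-\eps,\delta]$ as $s_0\ge\dots\ge s_{m-1}$, each repeated according to the rank of its residue. Then $m\le\dim V$ and \eqref{eq:compare} holds.
\end{theorem}

Thus $\bG$ behaves near $\delta$ like the resolvent of a selfadjoint operator. As a consequence, the Lax--Phillips count extends to small critical exponents.

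\begin{corollary}[Uniform lattice point count]\label{cor:count}
In the setting of Theorem~\ref{thm:main}, there are numbers $a_j\ge0$, depending on $\Gamma'$, such that $\sum_ja_j\le C$ and
\[
 \Big|\,\#\{g\in\Gamma':|g|\le T\}-\sum_{j<m}a_je^{s_jT}\Big|
 \le Ce^{(\delta-\eps/8)T},\qquad T\ge1 .
\]
The constant $C$ does not depend on $\Gamma'$.
\end{corollary}

The proofs are given in Section~\ref{sec:proof} and have three parts. First we write $e^{-s\,d(o,\cdot)}$ as a superposition of its translates, up to a faster decaying error. At $s=\delta$ the coefficients are the law of a random walk on $\Gamma$. Then we combine this identity with $|g|=|g^{-1}|$ to express $\bG$ through the inverse of a Hermitian operator function. The derivative of this function is positive on almost invariant vectors, and the Dirichlet form of the walk controls all other vectors. This gives Theorem~\ref{thm:disc}. Finally, an estimate of Dolgopyat type for the same walk removes the poles away from the real axis. Only this last part uses constant curvature.

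\begin{remark}[The spectral gap]
By \eqref{eq:compare}, a family of covers has a common strip at $\delta$ which is free of other resonances if and only if its Schreier graphs are expanders. The width of the strip is of order $\lambda_1$.
\end{remark}

\begin{remark}[Variable curvature]
Theorem~\ref{thm:disc} applies to the fundamental group of any closed manifold of curvature at most $-1$, where $\delta$ is the topological entropy. In variable curvature we prove reality in a disc only, not in a strip. In all cases $\eps_0$, $\eps$ and $C$ depend on the action of $\Gamma$, on $o$ and on $S$, and we do not compute them.
\end{remark}

Trees show the limits of Theorem~\ref{thm:disc}.

\begin{proposition}[Optimality]\label{prop:sharp}
Let $\Gamma$ be a free group of rank at least two acting on its Cayley tree, and let $U$ range over its unitary characters.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
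\item Non-real poles of $\bG$ accumulate at $\delta/2$, and $\delta+i\pi$ is a pole for some $U$. Hence $\eps_0\le\delta/2$, and the disc cannot be replaced by a strip.
\item There are arbitrarily small changes of the lengths of the oriented edges, violating $|g|=|g^{-1}|$, for which non-real poles accumulate at the critical exponent.
\end{enumerate}
\end{proposition}

\subsection{Related literature}

Our results belong to the theory of resonances of covers, while the method is close to the theory of operators with a reversal symmetry.

\paragraph{Resonances of covers.}
For a single manifold, a resonance-free strip at $\delta$ is due to Naud \cite{Naud05} for surfaces and follows from the work of Stoyanov \cite{Stoyanov} in higher dimension. Both use the method of Dolgopyat \cite{Dolgopyat}. Strips which are uniform over congruence covers were obtained by Oh and Winter \cite{OW} and by Sarkar \cite{Sarkar}. For arbitrary covers of surfaces, Magee and Naud \cite{MN} found a uniform strip at high frequency. Soares \cite{Soares} enlarged it to a resonance-free region whose width tends to zero at the real axis. He also proved a uniform gap for two-sided expanders, with a width exponentially small in the inverse of the graph gap. These results do not locate the resonances close to $\delta$.

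The closest work is \cite[Theorem~1.3]{JNS}, with its extension to a strip in \cite{Naud18}; both treat abelian covers of surfaces. To our knowledge, reality for general covers with $\delta\le n/2$ was open, already for surfaces. The comparison of the Laplace spectrum with the spectrum of the Schreier graph goes back to Brooks \cite{Brooks} and Burger \cite{Burger} for closed manifolds. Bourgain, Gamburd and Sarnak \cite{BGS} extended it to surfaces with $\delta>1/2$.

\paragraph{Reversal symmetry and random walks.}
For finite graphs, Kotani and Sunada \cite{KS} confined the non-real poles of the Ihara zeta function by means of a Hermitian quadratic pencil. The function $\bN$ of Section~\ref{sec:herm} plays the role of that pencil. Hermitian operator functions with positive derivative are a classical subject \cite{Markus}. For kinetic Fokker--Planck operators, velocity reversal was used to prove that small eigenvalues are real in \cite{HHS}. It was combined with a coercivity estimate to obtain a resolvent bound of the form \eqref{eq:res} in \cite[Proposition~3.1]{Sun}.

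Operator-valued Poincar\'e series appear in \cite{CDST}. Connell and Muchnik \cite{CM} realized the Patterson--Sullivan measure as a stationary measure by a greedy algorithm, and Li \cite[Theorem~A.1]{LNP} obtained an exponential moment. Proposition~\ref{prop:disc} is a version of their construction which is holomorphic in $s$ and is valid inside the space. The seminorm in Section~\ref{sec:far} is a Besov seminorm in the spirit of \cite{BP}.

\subsection{Organization of the paper}

Section~\ref{sec:geom} collects the geometric preliminaries, whose proofs are in Appendix~\ref{apx}. Section~\ref{sec:proof} proves Theorems~\ref{thm:main} and~\ref{thm:disc} and Corollary~\ref{cor:count}. Section~\ref{sec:sharp} proves Proposition~\ref{prop:sharp}.

\paragraph{Notation.}
The positive constants $c$ and $C$ may vary between occurrences. They never depend on the representation $U$. We write $f\asymp g$ if $cg\le f\le Cg$. For an operator function $\bF$ we put $\bF^\sharp(s)=\bF(\bar s)^*$.

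\section{The orbit, its boundary, and the conformal density}\label{sec:geom}

Let $\overline Y=Y\cup\partial Y$, and let $\Lambda\subset\partial Y$ be the limit set of $\Gamma$.

\paragraph{Gromov products.}
For $x,z\in Y$ let $\rho(x,z)=\exp\big(-\frac12(|x|+|z|-d(x,z))\big)$. By \cite[Sections~4 and~5]{NS}, the function $\rho$ extends continuously to $\overline Y\times\overline Y$ and satisfies the triangle inequality and Ptolemy's inequality. It is a metric on $\partial Y$, and $e^{-|x|}\le\rho(x,\cdot)\le1$ for $x\in Y$. For $x\in Y$, $z\in\overline Y$ and $g\in\Gamma$ we set
\[
 w_x(z)=e^{|x|}\rho(x,z)\ge1,\qquad b_x(z)=2\log w_x(z)-|x|,\qquad \beta(g,z)=b_{g^{-1}}(z).
\]
If $z\in Y$, then $b_x(z)=d(x,z)-|z|$ and $\beta(g,z)=|gz|-|z|$. In particular $\beta$ is a cocycle. The triangle inequalities for $d$ and $\rho$ give
\begin{equation}\label{eq:lip}
 |b_x|\le|x|,\qquad |b_x(z)-b_x(z')|\le2e^{|x|}\rho(z,z'),\qquad
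 w_g(gy)\le e^{|y|},\qquad e^{-|y|}\le\frac{w_{gy}}{w_g}\le e^{|y|}.
\end{equation}

\paragraph{The Patterson--Sullivan density.}
We use the following standard facts \cite{Coornaert,Bourdon}. There is a probability measure $\mu$ on $\Lambda$ such that the measures $\mu_x=e^{-\delta b_x}\mu$ satisfy $g_*\mu_x=\mu_{gx}$. For $\xi\in\Lambda$, $0<r\le1$ and $T\ge0$,
\begin{equation}\label{eq:ahlfors}
 \mu\{\xi':\rho(\xi,\xi')\le r\}\asymp r^\delta,\qquad
 \#\{g\in\Gamma:|g|\le T\}\asymp e^{\delta T}.
\end{equation}
The word length of $g$ is at most $C(1+|g|)$. There is $r_0\ge1$ such that every geodesic from $o$ to a point of $\Gamma o\cup\Lambda$ stays within distance $r_0$ of $\Gamma o$. For integers $j\ge0$ we define the shells
\[
 \Gamma_j=\{g\in\Gamma:j-r_0\le|g|\le j+r_0\}.
\]

\begin{lemma}[Shells]\label{lem:shell}
\textup{(a)} If $p>\delta$, then $\sum_{g\in\Gamma_j}w_g(z)^{-p}\le C_p$ for all $j$ and all $z\in\overline Y$.

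\textup{(b)} If $z\in\Lambda$, or if $z\in\Gamma o$ and $|z|\ge j$, then $w_g(z)\le e^{r_0}$ for some $g\in\Gamma_j$.
\end{lemma}

\begin{lemma}[Moving points]\label{lem:move}
Let $r>0$. There is a finite set $F\subset\Gamma$ such that, for all $x\in Y$ and $\zeta\in\Lambda$, there are $h,h'\in F$ with $\beta(h,x)\ge1$ and $\rho(h'x,\zeta)\le r$.
\end{lemma}

\paragraph{Cross ratios.}
The last lemma is the only geometric fact which needs constant curvature. Put
\[
 [\xi,\xi';z,z']=\log\frac{\rho(z,\xi')\,\rho(z',\xi)}{\rho(z,\xi)\,\rho(z',\xi')} .
\]

\begin{lemma}[Non-integrability]\label{lem:ni}
Let $Y=\HH$. There is $c_*\in(0,1)$ with the following property. For all $\xi\in\Lambda$ and $0<r\le c_*$ there are $\xi_1,\zeta_1,\zeta_2\in\Lambda$ such that
\[
 \rho(\xi,\xi')\le2r\qquad\text{and}\qquad c_*r\le\big|[\xi,\xi';z_1,z_2]\big|\le r/c_*
\]
for all $\xi'\in\Lambda$ and $z_1,z_2\in\overline Y$ with $\rho(\xi',\xi_1)\le c_*r$ and $\rho(z_i,\zeta_i)\le c_*$.
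\end{lemma}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:disc}}\label{sec:proof}

Sections~\ref{sec:discr} and~\ref{sec:herm} use Assumption~\ref{ass} only. Constant curvature enters in Section~\ref{sec:far}.

\subsection{The discretization of the kernel}\label{sec:discr}

\begin{proposition}[Holomorphic discretization]\label{prop:disc}
There is $0<\eta\le\min(1,\delta/12)$ with the following property. For every $x\in Y$ there are functions $K^x_s$ on $\Gamma$ and $A^x_s$ on $Y$, holomorphic in $|s-\delta|<\eta$ and real for real $s$, such that
\begin{gather}
 e^{-s\,d(x,z)}=\sum_{g\in\Gamma}K^x_s(g)\,e^{-s\,d(g,z)}+A^x_s(z),\qquad z\in Y,\label{eq:disc}\\
 |K^x_s(g)|\le C_xe^{-(\delta+\eta)|g|},\qquad |A^x_s(gy)|\le C_{x,y}\,e^{-(\delta+\eta)|g|}.\label{eq:tails}
\end{gather}
The constant $C_{x,y}$ is locally bounded in $y$. Moreover, $K=K^o_\delta$ and $A=A^o_\delta$ satisfy $K>0$, $A\ge0$ and $A(o)>0$.
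\end{proposition}

\begin{proof}
Let $0<\alpha\le\min(1,\delta/12)$ and $\kappa>0$ be chosen below, and let $|s-\delta|<\alpha$. Put $j_0=0$ if $x=o$, and $j_0=\lceil4\delta e^{|x|}/\alpha\rceil$ otherwise. We define functions on $Y$ by
\begin{equation}\label{eq:rec}
 f_{j_0}=e^{-sb_x},\qquad f_{j+1}=f_j-\kappa\sum_{g\in\Gamma_j}f_j(g)\,w_g^{-2s}.
\end{equation}

\textbf{Control of the oscillation.} We claim that $f_j=e^{u_j}$ with
\begin{equation}\label{eq:osc}
 |u_j(z)-u_j(z')|\le\alpha\log\big(1+e^j\rho(z,z')\big),\qquad z,z'\in Y.
\end{equation}
For $j=j_0$ this follows from \eqref{eq:lip}, because $\log(1+e^{j_0}\rho)\ge j_0\rho$ for $0\le\rho\le1$. Assume \eqref{eq:osc} for some $j$. Then $f_{j+1}=f_j(1-\kappa q_j)$, where
\[
 q_j(z)=\sum_{g\in\Gamma_j}w_g(z)^{-2\delta}e^{\phi_g(z)},\qquad
 \phi_g(z)=u_j(g)-u_j(z)-2(s-\delta)\log w_g(z).
\]
In the rest of this step the constants do not depend on $\alpha,\kappa,j,s,x$. Since $e^j\rho(g,\cdot)\le e^{r_0}w_g$, we have $|\phi_g|\le3\alpha\log(2e^{r_0}w_g)$. Hence $|e^{\phi_g}-1|\le C\alpha\,w_g^{\delta/2}$. By Lemma~\ref{lem:shell}(a), the moduli of the terms of $q_j$ add up to at most a constant $C_1$, and
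\[
 \Big|q_j-\sum_{g\in\Gamma_j}w_g^{-2\delta}\Big|\le C\alpha .
\]
Let $c_0=\frac12e^{-2\delta r_0}$ and fix $\alpha$ with $C\alpha\le c_0$. Lemma~\ref{lem:shell}(b) then gives
\begin{equation}\label{eq:qpos}
 \Ree q_j(z)\ge c_0\qquad\text{if }z\in\Gamma o\text{ and }|z|\ge j.
\end{equation}
Next let $\ell=e^j\rho(z,z')$. By \eqref{eq:osc} and \eqref{eq:lip}, the logarithm of each term of $q_j$ changes by at most $C\ell$ between $z$ and $z'$. Therefore $|q_j(z)-q_j(z')|\le C_2\min(1,\ell)$. We fix
\[
 \kappa=\min\Big\{\frac1{2C_1},\ \frac{c_0}{C_1^2},\ \frac{\alpha}{4C_2}\Big\}.
\]
Then $|\kappa q_j|\le\frac12$, and $u_{j+1}=u_j+\log(1-\kappa q_j)$ satisfies
\[
 |u_{j+1}(z)-u_{j+1}(z')|\le\alpha\log(1+\ell)+\tfrac\alpha2\min(1,\ell)\le\alpha\log(1+e\ell).
\]
This proves the claim.

\textbf{Decay.} Choose $0<\eta\le\alpha$ with $1-\kappa c_0\le e^{-4\eta}$, and let $|s-\delta|<\eta$. At the points in \eqref{eq:qpos} we have $|1-\kappa q_j|^2\le1-2\kappa c_0+\kappa^2C_1^2\le e^{-4\eta}$. Everywhere we have $|1-\kappa q_j|\le\frac32$. Consequently
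\begin{equation}\label{eq:fdecay}
 |f_j(g)|\le C_xe^{-2\eta j}\qquad\text{if }g\in\Gamma\text{ and }j_0\le j\le\max(j_0,|g|+r_0).
\end{equation}
By \eqref{eq:rec} and Lemma~\ref{lem:shell}(a), it follows that $|f_{j+1}-f_j|\le C_xe^{-2\eta j}$ on $Y$. Thus $f_j$ converges uniformly to a function $f_\infty$. For $j=\max(j_0,\lfloor|g|\rfloor)$, the bounds \eqref{eq:osc} and \eqref{eq:lip} give $|f_j(gy)|\le C_{x,y}|f_j(g)|$. Hence $|f_\infty(gy)|\le C_{x,y}e^{-2\eta|g|}$.

\textbf{The identity.} We have $e^{-s|z|}w_g(z)^{-2s}=e^{-s|g|}e^{-s\,d(g,z)}$. Summing \eqref{eq:rec} over $j$ and multiplying by $e^{-s|z|}$, we obtain \eqref{eq:disc} with
\[
 K^x_s(g)=\kappa e^{-s|g|}\sum_{j\ge j_0:\ g\in\Gamma_j}f_j(g),\qquad A^x_s(z)=e^{-s|z|}f_\infty(z).
\]
The bounds \eqref{eq:tails} follow from the previous step. Holomorphy, and reality for real $s$, are inherited from \eqref{eq:rec}.

If $x=o$ and $s=\delta$, then $0\le\kappa q_j\le\frac12$. All $f_j$ are then positive, so that $K>0$ and $A\ge0$. Finally $w_g(o)=e^{|g|}$, whence $\sum_jq_j(o)\le C\sum_ge^{-3\delta|g|/2}<\infty$. Therefore $A(o)=\prod_j(1-\kappa q_j(o))>0$.
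\end{proof}

We record the properties of $K$ which are used below. By \eqref{eq:tails} and Lemma~\ref{lem:shell}(a),
\begin{equation}\label{eq:moment}
 \sum_gK(g)\,e^{\eta|g|/2}\,e^{-p\,b_g(z)}\le C,\qquad z\in\overline Y,\quad\tfrac34\delta\le p\le\delta .
\end{equation}
In particular $\sum_gK(g)e^{-\delta b_g}$ converges uniformly on $\overline Y$. By \eqref{eq:disc} it equals $1-e^{\delta|z|}A(z)$ at $z\in Y$, and $e^{\delta|z|}A(z)$ tends to zero along the orbit. Hence
\begin{equation}\label{eq:harm}
 \sum_gK(g)e^{-\delta b_g}\le1\ \text{ on }Y,\qquad \sum_gK(g)e^{-\delta b_g}=1\ \text{ on }\Lambda .
\end{equation}
The second relation says that $\sum_gK(g)\,g_*\mu=\mu$. Comparing total masses, we see that $K$ is a probability measure on $\Gamma$.

\subsection{The Hermitian family and the bound near the critical exponent}\label{sec:herm}

We now prove Theorem~\ref{thm:disc}. For $v\in V$ let
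\[
 \cE(v)=\langle\Delta_Uv,v\rangle=\tfrac12\sum_{a\in S}\|v-U(a)v\|^2 .
\]
Writing $g$ as a word in $S$ gives $\|v-U(g)v\|\le C(1+|g|)\,\cE(v)^{1/2}$. The functions $F$ on $\Gamma$ with $\sum_g(1+|g|)|F(g)|<\infty$ form a Banach algebra under convolution. For such a function, let $\bF=\sum_gF(g)U(g)$ and $\mathsf f=\sum_gF(g)$. Then
\begin{equation}\label{eq:almost}
 \|\bF v-\mathsf fv\|+\|\bF^*v-\bar{\mathsf f}v\|\le C_F\,\cE(v)^{1/2}.
\end{equation}
By \eqref{eq:tails}, the functions $K^o_s$ and $A^o_s|_{\Gamma o}$ are holomorphic families in this algebra. Let $\bK(s)$ and $\bA(s)$ be the corresponding operators, let $\mathsf k(s)$ and $\mathsf a(s)$ be the corresponding sums, and put $\bL=I-\bK$. These operators and their derivatives are bounded near $\delta$, uniformly in $U$. Our starting point is the pair of identities
\begin{equation}\label{eq:two}
 \bL(s)\bG(s)=\bA(s),\qquad \bG^\sharp(s)=\bG(s),\qquad\Ree s>\delta,\quad|s-\delta|<\eta .
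\end{equation}
The first is \eqref{eq:disc}, and the second follows from $|g^{-1}|=|g|$.

\textbf{The trivial representation.} We know that $\mathsf k(\delta)=1$ and $\mathsf a_0:=\mathsf a(\delta)>0$. By \eqref{eq:ahlfors}, the scalar series $\sum_ge^{-s|g|}$ is at most $C/(s-\delta)$ as $s\downarrow\delta$. The first identity in \eqref{eq:two} then gives $1-\mathsf k(s)\ge\mathsf a(s)(s-\delta)/C$. Hence
\begin{equation}\label{eq:kprime}
 \mathsf k'(\delta)<0 .
\end{equation}

\textbf{The Hermitian family.} For a constant $t>0$ we put
\[
 \bB=\bA+t\bL,\qquad \bM=\bB\bL^\sharp .
\]
For $\Ree s>\delta$, \eqref{eq:two} gives $\bB=\bL(\bG+t)$ and $\bM=\bL(\bG+t)\bL^\sharp=\bM^\sharp$. By analytic continuation,
\begin{equation}\label{eq:sym}
 \bM=\bM^\sharp=\bL\bB^\sharp\qquad\text{for }|s-\delta|<\eta .
\end{equation}
Thus $\bM(s)$ is selfadjoint for real $s$, on both sides of $\delta$.

\textbf{Coercivity at $s=\delta$.} In this step all operators are evaluated at $\delta$. Since $K$ is a positive probability measure with finite second moment,
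\[
 \Ree\langle\bL v,v\rangle=\tfrac12\sum_gK(g)\|v-U(g)v\|^2\asymp\cE(v).
\]
Together with \eqref{eq:almost} this yields
\begin{align*}
 \Ree\langle\bB v,v\rangle&\ge\mathsf a_0\|v\|^2-C\cE(v)^{1/2}\|v\|+ct\,\cE(v),\\
 \langle\bM v,v\rangle&=\mathsf a_0\Ree\langle\bL^*v,v\rangle+\Ree\langle\bL^*v,(\bA^*-\mathsf a_0)v\rangle+t\|\bL^*v\|^2 .
\end{align*}
The middle term of the second line is at most $C\cE(v)^{1/2}\|\bL^*v\|$ in absolute value. Also $\|\bL^*v\|\le C\cE(v)^{1/2}$. By Young's inequality we can fix $t$, independently of $U$, so that
\begin{equation}\label{eq:coerc}
 \Ree\langle\bB(\delta)v,v\rangle\ge\tfrac12\mathsf a_0\|v\|^2,\qquad
 \langle\bM(\delta)v,v\rangle\asymp\cE(v).
\end{equation}

\textbf{Positivity of the derivative.} In the trivial representation, $\bM'(\delta)$ is the number $\mathsf m=-\mathsf a_0\mathsf k'(\delta)$, which is positive by \eqref{eq:kprime}. So \eqref{eq:almost} and Young's inequality give, for every $U$,
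\[
 \langle\bM'(\delta)v,v\rangle\ge\tfrac12\mathsf m\|v\|^2-C\cE(v).
\]
The negative term is compensated by \eqref{eq:coerc}. Indeed, for a large constant $\ell$ the function
\[
 \bN(s)=e^{\ell(s-\delta)}\bM(s)
\]
satisfies $\bN^\sharp=\bN$ and $\bN'(\delta)=\bM'(\delta)+\ell\bM(\delta)\ge\mathsf m/2$. The bounds on $\bB'$ and $\bN''$ do not depend on $U$. Hence there is $\eps_0<\eta$, independent of $U$, such that for $s\in\mathbb D$
\begin{equation}\label{eq:pos}
 \Ree\langle\bB(s)v,v\rangle\ge\tfrac14\mathsf a_0\|v\|^2,\qquad
 \Ree\langle\bN'(s)v,v\rangle\ge\tfrac14\mathsf m\|v\|^2,\qquad\|\bN'(s)\|\le C .
\end{equation}
In particular $\bB$ and $\bB^\sharp$ are invertible on $\mathbb D$.

\textbf{The resolvent bound.} Let $s=\sigma+i\tau\in\mathbb D$. Since $\bN(\sigma)$ is selfadjoint,
\[
 \Imm\langle\bN(s)v,v\rangle=\int_0^\tau\Ree\langle\bN'(\sigma+iy)v,v\rangle\dd y .
\]
By \eqref{eq:pos} we get $|\langle\bN(s)v,v\rangle|\ge\frac14\mathsf m|\tau|\|v\|^2$. For $\tau\ne0$, the operator $\bN(s)$ is therefore invertible, with $\|\bN(s)^{-1}\|\le4/(\mathsf m|\tau|)$. For real $s>\delta$ it is invertible because $\bN(s)\ge\frac14\mathsf m(s-\delta)$. When $\Ree s>\delta$, \eqref{eq:sym} now shows that $\bL=\bM(\bB^\sharp)^{-1}$ is invertible. Since $\bG+t=\bL^{-1}\bB$, we obtain
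\begin{equation}\label{eq:factor}
 \bG(s)+t=e^{\ell(s-\delta)}\,\bB^\sharp(s)\,\bN(s)^{-1}\,\bB(s).
\end{equation}
This formula gives the continuation of $\bG$ and the bound \eqref{eq:res}.

\textbf{The poles.} Let $\dim V<\infty$. Then $\bN^{-1}$ is meromorphic in $\mathbb D$, and the bound just proved shows that its poles are real and simple. Let $\bQ$ be the residue at a pole $\sigma$, and let $\Pi$ be the orthogonal projection onto $\ker\bN(\sigma)$. Expanding $\bN\bN^{-1}=\bN^{-1}\bN=I$ at $\sigma$, we find $\bQ=\Pi\bQ\Pi$ and $\Pi\bN'(\sigma)\Pi\,\bQ=\Pi$. By \eqref{eq:pos}, $\bQ$ is positive semidefinite of rank $\dim\ker\bN(\sigma)$. By \eqref{eq:factor}, the same holds for the residue of $\bG$.

Let $\nu_0(\sigma)\le\nu_1(\sigma)\le\cdots$ be the eigenvalues of $\bN(\sigma)$ for real $\sigma\in\mathbb D$. The min--max principle, \eqref{eq:coerc} and \eqref{eq:pos} give
\[
 \nu_j(\delta)\asymp\lambda_j,\qquad \nu_j(\sigma')-\nu_j(\sigma)\asymp\sigma'-\sigma\quad(\sigma<\sigma').
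\]
Each $\nu_j$ thus has at most one zero in $(\delta-\eps,\delta]$. If it has one, say $s_j$, then $\delta-s_j\asymp\lambda_j$. If it has none, then $\lambda_j\ge c\eps$. Since the $\nu_j$ are ordered, those which have a zero are $\nu_0,\dots,\nu_{m-1}$ for some $m$, and their zeros are nonincreasing in $j$. These zeros are the poles of $\bG$, counted with multiplicity. This proves Theorem~\ref{thm:disc}.\qed

\subsection{Continuation away from the real axis}\label{sec:far}

We write $\jt=\max(1,|\tau|)$.

\begin{proposition}[Uniform strip]\label{prop:far}
Let $Y=\HH$ and $0<\tau_0\le1$. There are $\eps_1>0$ and $C$ with the following property. For every $U$ and all $|x|,|y|\le1$, the function $\bG(s;x,y)$ extends holomorphically to the set of $s=\sigma+i\tau$ with $|\sigma-\delta|<\eps_1$ and $|\tau|>\tau_0$. On this set $\|\bG(s;x,y)\|\le C\jt^{1/2}$.
\end{proposition}

\begin{proof}
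Fix $y$ with $|y|\le1$, and let $\omega=\eta/4$ and $p=\delta-\omega$. In this proof $|\cdot|$ also denotes the norm of $V$. For $f\colon\Lambda\cup\Gamma y\to V$ we set
\[
 \|f\|^2=\int|f|^2\dd\mu,\qquad
 D(f)^2=\sum_{x\in\Gamma y}e^{-p|x|}\int|f(x)-f(\xi)|^2\dd\mu_x(\xi).
\]
Let $\mathcal B$ be the Banach space on which $\|f\|+D(f)$ is finite. We shall invert $I-\cP_s$ on $\mathcal B$, where
\[
 \cP_sf(z)=\sum_gK(g)\,e^{-(s-\delta)\beta(g,z)}\,U(g)^{-1}f(gz).
\]

\emph{Step 1: three estimates on $\mathcal B$.} For $x\in\Gamma y$ we have $\mu_x(\Lambda)\asymp1$. By \eqref{eq:lip}, Lemma~\ref{lem:shell}(a) also holds with $w_{gy}$ in place of $w_g$. The first estimate is
\begin{equation}\label{eq:sum}
 \sum_{x\in\Gamma y}e^{-p|x|}e^{-\delta b_x(\xi)}\min\big(1,B\rho(x,\xi)\big)^2\le CB^\omega,\qquad\xi\in\Lambda,\quad B\ge1 .
\end{equation}
Indeed, the summand is at most $e^{\omega|x|}w_x(\xi)^{2\omega-2\delta}\min(1,Be^{-|x|})^{2\omega}$. The sum is therefore at most $C\sum_je^{\omega j}\min(1,Be^{-j})^{2\omega}$, which gives \eqref{eq:sum}.

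The second estimate is
\begin{equation}\label{eq:eval}
 \sum_{x\in\Gamma y}e^{-\sigma|x|}|f(x)|\le C_\sigma\big(\|f\|+D(f)\big),\qquad\sigma>\delta .
\end{equation}
To prove it, write $|f(x)|\le C\int|f(x)-f|\dd\mu_x+C\int|f|\dd\mu_x$. The first term is handled by the Cauchy--Schwarz inequality, since $2\sigma-p>\delta$. For the second we use $\sum_xe^{-\sigma|x|}e^{-\delta b_x}=\sum_xe^{(\delta-\sigma)|x|}w_x^{-2\delta}\le C_\sigma$.

The third estimate is
\begin{equation}\label{eq:besov}
 r^{-\delta}\iint_{\rho(\xi,\xi')\le2r}|f(\xi)-f(\xi')|^2\dd\mu(\xi)\dd\mu(\xi')\le Cr^\omega D(f)^2,\qquad0<r\le1 .
\end{equation}
Let $j=\lceil\log(1/r)\rceil$. By Lemma~\ref{lem:shell}(b), every pair $\xi,\xi'$ in this integral lies in one of the sets $B_x=\{w_x\le C\}\cap\Lambda$ with $x\in\Gamma_jy$. We have $\mu(B_x)\le Cr^\delta$, and $\mu\le Cr^\delta\mu_x$ on $B_x$. Comparing $f(\xi)$ and $f(\xi')$ with $f(x)$, we bound the left-hand side by $Cr^\delta\sum_{x\in\Gamma_jy}\int|f(x)-f|^2\dd\mu_x$. This gives \eqref{eq:besov}, because $r^\delta\asymp r^\omega e^{-p|x|}$.

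\emph{Step 2: the Lasota--Yorke inequality.} The relation $g_*\mu_x=\mu_{gx}$ gives
\[
 \|f\circ g\|^2=\int e^{-\delta b_g}|f|^2\dd\mu,\qquad
 D(f\circ g)^2=\sum_{x\in\Gamma y}e^{-p\,b_g(x)}e^{-p|x|}\int|f(x)-f|^2\dd\mu_x .
\]
Fix $x$, and regard $P=e^{-\delta b_g(x)}$ as a random variable under $K$. It has mean at most one by \eqref{eq:harm}. By Lemma~\ref{lem:move} and $K>0$, we have $P\le e^{-\delta}$ with probability at least $c$. The function $1+\frac p\delta(P-1)-P^{p/\delta}$ is nonnegative, and it is bounded below by a positive constant for $P\le e^{-\delta}$. Hence $P^{p/\delta}$ has mean at most $\theta^2$, for some $\theta<1$ independent of $x$. It follows that
\begin{equation}\label{eq:avg}
 \sum_gK(g)\|f\circ g\|^2=\|f\|^2,\qquad\sum_gK(g)D(f\circ g)^2\le\theta^2D(f)^2 .
\end{equation}
Fix $\tau\in\mathbb R$, let $|s-\delta-i\tau|<\omega/2$, and put $e_g=e^{-(s-\delta)\beta(g,\cdot)}$. By \eqref{eq:lip},
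\[
 |e_g|\le e^{|\Ree s-\delta||g|},\qquad
 |e_g(x)-e_g(\xi)|\le2e^{|\Ree s-\delta||g|}\min\big(1,2\jt e^{|g|}\rho(x,\xi)\big).
\]
Therefore \eqref{eq:sum} gives
\[
 D(e_g\,f\circ g)\le e^{|\Ree s-\delta||g|}\Big(D(f\circ g)+C\jt^{\omega/2}e^{\omega|g|/2}\|f\circ g\|\Big).
\]
We sum over $g$ with the Cauchy--Schwarz inequality and \eqref{eq:moment}. With the notation $D_\tau=\jt^{-\omega/2}D$, this shows that $\cP_s$ is holomorphic in the disc $|s-\delta-i\tau|<\omega/2$. It is bounded there for the norm $\|f\|+D_\tau(f)$, uniformly in $\tau$. For $\cP=\cP_{\delta+i\tau}$ we use \eqref{eq:avg} as well, and find $\|\cP f\|\le\|f\|$ and $D_\tau(\cP f)\le\theta D_\tau(f)+C\|f\|$. By iteration,
\begin{equation}\label{eq:LY}
 D_\tau(\cP^kf)\le\theta^kD_\tau(f)+C_3\|f\|,\qquad k\ge1 .
\end{equation}

\emph{Step 3: cancellation.} Let $|\tau|\ge\tau_0$ and $k\ge1$. The constants of this step may depend on $\tau_0$, but not on $\tau$ or $k$. Let $W=g_k\cdots g_1$, with independent factors of law $K$. Then $F=\cP^kf$ is given on $\Lambda$ by
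\[
 F(\xi)=\E\,T(\xi),\qquad T(\xi)=e^{-i\tau\beta(W,\xi)}U(W)^{-1}f(W\xi).
\]
By \eqref{eq:avg}, the variance $\mathcal V(\xi)=\E|T(\xi)-F(\xi)|^2$ satisfies $\int\mathcal V\dd\mu=\|f\|^2-\|F\|^2$. For $\xi,\xi'\in\Lambda$ let
\[
 \vartheta=\tau\big(\beta(W,\xi)-\beta(W,\xi')\big)=2\tau\log\frac{\rho(W^{-1},\xi)}{\rho(W^{-1},\xi')} .
\]
Then $|T(\xi')-e^{i\vartheta}T(\xi)|=|f(W\xi')-f(W\xi)|$. Consequently
\begin{equation}\label{eq:var}
 \operatorname{Var}(e^{i\vartheta})\,|F(\xi)|^2\le\E\big|F(\xi')-e^{i\vartheta}F(\xi)\big|^2
 \le3\mathcal V(\xi)+3\mathcal V(\xi')+3\,\E|f(W\xi)-f(W\xi')|^2 .
\end{equation}

We apply Lemma~\ref{lem:ni} with $r=c_*/(2\jt)$. Conditioning on $g_2,\dots,g_k$ and using Lemma~\ref{lem:move}, we see that each of the events $\rho(W^{-1},\zeta_i)\le c_*$, $i=1,2$, has probability at least $c$. Let $\rho(\xi',\xi_1)\le c_*r$. Two values of $\vartheta$, one from each event, differ by $2\tau$ times a cross ratio as in the lemma. The modulus of their difference thus lies in $[c_*^2\tau_0,1]$. Hence $\operatorname{Var}(e^{i\vartheta})\ge c_3$ for a constant $c_3>0$.

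Call a pair $(\xi,\xi')$ \emph{good} if $\rho(\xi,\xi')\le2r$ and $\operatorname{Var}(e^{i\vartheta})\ge c_3$. By \eqref{eq:ahlfors}, the good partners of each $\xi$ have measure at least $cr^\delta$. Each point has partners of measure at most $Cr^\delta$. We integrate \eqref{eq:var} over the good pairs, divide by $r^\delta$, and apply \eqref{eq:besov} to $f\circ W$. Since $\E D(f\circ W)^2\le\theta^{2k}D(f)^2$, this gives
\[
 \|F\|^2\le C\big(\|f\|^2-\|F\|^2\big)+C\theta^{2k}D_\tau(f)^2 .
\]
Therefore, for some $c_4\in(0,1)$,
\begin{equation}\label{eq:dolg}
 \|\cP^kf\|\le(1-c_4)\|f\|+C\theta^kD_\tau(f).
\end{equation}

\emph{Step 4: inversion.} We equip $\mathcal B$ with the norm $\|f\|_\tau=\|f\|+\frac{c_4}{2C_3}D_\tau(f)$. By \eqref{eq:LY} and \eqref{eq:dolg}, there is a fixed $k$ for which $\|\cP^k\|_\tau\le1-c_4/2$. Hence $\|(I-\cP)^{-1}\|_\tau\le C$. Step~2 and Cauchy's estimate give $\|\cP_{\sigma+i\tau}-\cP\|_\tau\le C|\sigma-\delta|$ for $|\sigma-\delta|\le\omega/4$. So there is $0<\eps_1\le\omega/4$ such that
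\begin{equation}\label{eq:inv}
 \|(I-\cP_{\sigma+i\tau})^{-1}\|_\tau\le C,\qquad|\sigma-\delta|<\eps_1,\quad|\tau|\ge\tau_0 .
\end{equation}

\emph{Step 5: return to the Poincar\'e series.} We define
\[
 \mathcal S_sf=\sum_he^{-s|hy|}U(h)^{-1}f(hy),\qquad
 \mathcal R_sf=\sum_hA(hy)\,e^{-(s-\delta)|hy|}U(h)^{-1}f(hy).
\]
By \eqref{eq:eval} and \eqref{eq:tails}, these maps from $\mathcal B$ to $V$ are bounded and holomorphic for $\Ree s>\delta$ and for $\Ree s>\delta-\eta$, respectively. In $\mathcal S_s$ we insert the identity
\[
 e^{-\delta|hy|}=A(hy)+\sum_gK(g)e^{-\delta|g^{-1}hy|},
\]
and we substitute $h=gh'$ in the double sum, which converges absolutely. The result is $\mathcal S_s=\mathcal R_s+\mathcal S_s\cP_s$. By \eqref{eq:inv}, the formula $\mathcal S_s=\mathcal R_s(I-\cP_s)^{-1}$ continues $\mathcal S_s$ to the set in the statement.

Finally let $f_s=e^{-sb_x}v$, with $|x|\le1$ and $v\in V$. This is a holomorphic family in $\mathcal B$, and $\|f_s\|_\tau\le C|v|$ by \eqref{eq:lip} and \eqref{eq:sum}. Moreover $\mathcal S_sf_s=\bG(s;y,x)v$. Since $|\mathcal R_sf|\le C\jt^{\omega/2}\|f\|_\tau$ and $\omega\le1$, the proposition follows.
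\end{proof}

\subsection{Conclusion of the proof}

Let $Y=\HH$, and let $\eps_1$ be given by Proposition~\ref{prop:far} with $\tau_0=\eps_0/2$. We fix $0<\eps<\min(\eps_0/2,\eps_1)$ such that $(\delta-\eps,\delta)$ contains no point of $n/2-\{1,2,\dots\}$. Let $U$ be the representation on $V=\ell^2(\Gamma/\Gamma')$.

\textbf{From the resolvent to the Poincar\'e series.} Functions on $X'$ correspond to functions $u\colon\HH\to V$ with $u(gx)=U(g)u(x)$. For $\Ree s>n$, the operator $R_{X'}(s)$ then has the kernel $\sum_gR_0(s;x,gy)U(g)$. Here $R_0$ is the resolvent kernel of $\HH$, which is holomorphic for $\Ree s>0$. Its hypergeometric expression \cite{GZ,GN} gives, for $d(x,y)\ge1$ and locally uniformly in $s$,
\[
 R_0(s;x,y)=c_n(s)e^{-s\,d(x,y)}+O\big(e^{-(\Ree s+2)d(x,y)}\big),\qquad
 c_n(s)=\frac{\Gamma_{\rm E}(s)}{2\pi^{n/2}\,\Gamma_{\rm E}(s-\frac n2+1)},
\]
where $\Gamma_{\rm E}$ is Euler's function.

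Near a given pair $(x,y)$, we remove from the kernel the finitely many terms with $d(x,gy)\le1$. What remains solves a homogeneous elliptic equation in each variable, so it is a meromorphic family of smooth kernels. The sum of the error terms is holomorphic for $\Ree s>\delta-\eps$. Hence, in this half-plane, the polar parts of $R_{X'}(s)$ have smooth kernels, and at each $(x,y)$ they equal the polar parts of $c_n(s)\bG(s;x,y)$.

\textbf{Away from the real axis.} Let $s_*$ be a resonance with $\Ree s_*>\delta-\eps$ and $|\Imm s_*|>\tau_0$. By Proposition~\ref{prop:far}, the kernels of its polar coefficients vanish for $|x|,|y|\le1$. They are annihilated by a power of $\Delta-s_*(n-s_*)$ in each variable, so they are real analytic in each variable. They therefore vanish identically, which is a contradiction. Thus all resonances with $\Ree s>\delta-\eps$ lie in $\mathbb D$.

\textbf{Near the critical exponent.} Let $\bK^x(s)=\sum_gK^x_s(g)U(g)$. By Proposition~\ref{prop:disc}, the difference $\bG(\cdot\,;x,y)-\bK^x\bG(\cdot\,;o,y)$ is holomorphic in $\mathbb D$. Since $\bG(\cdot\,;o,y)=\bG(\cdot\,;y,o)^\sharp$, a second application shows that
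\[
 \bG(s;x,y)-\bK^x(s)\,\bG(s)\,(\bK^y)^\sharp(s)\quad\text{is holomorphic in }\mathbb D .
\]
By Theorem~\ref{thm:disc}, the poles of $R_{X'}$ in $\mathbb D$ are therefore real and simple, and they are among the poles of $\bG$.

Let $\sigma$ be a pole of $\bG$ with residue $\bZ$. The residue of $R_{X'}$ at $\sigma$ has the kernel $c_n(\sigma)\bK^x(\sigma)\bZ\bK^y(\sigma)^*$, so its rank is at most that of $\bZ$. At $x=y=o$ this kernel equals $c_n(\sigma)\bZ$. The two ranks thus agree unless $c_n(\sigma)=0$, that is, unless $\sigma\in n/2-\{1,2,\dots\}$. Theorem~\ref{thm:main} now follows from Theorem~\ref{thm:disc}.\qed

\begin{proof}[Proof of Corollary~\ref{cor:count}]
Let $v\in V$ be the indicator function of the trivial coset, so that
\[
 \phi(s)=\langle\bG(s)v,v\rangle=\sum_{g\in\Gamma'}e^{-s|g|}.
\]
Its residues $r_\sigma$ in $\mathbb D$ are nonnegative. On a circle $|s-\delta|=\varrho$ we have $|\varrho^2-(s-\delta)^2|=2\varrho|\Imm s|$. By \eqref{eq:res}, the function $(\varrho^2-(s-\delta)^2)\phi(s)$ is therefore bounded there by $C$. We integrate it over such a circle which avoids the poles, with $3\eps/2<\varrho<2\eps$. This gives $\sum_{\sigma>\delta-\eps}r_\sigma\le C$.

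The function
\[
 \psi(s)=\phi(s)-\sum_{\sigma>\delta-\eps}\frac{r_\sigma}{s-\sigma}
\]
is holomorphic for $\Ree s>\delta-\eps$, and $|\psi(s)|\le C/|\Imm s|$ in $\mathbb D$. The maximum principle, applied to $(\varrho^2-(s-\delta)^2)\psi(s)$ with $\varrho=3\eps/4$, bounds $\psi$ for $|s-\delta|\le\eps/2$. Together with Proposition~\ref{prop:far}, this gives $|\psi(\sigma+i\tau)|\le C\jt^{1/2}$ for $\sigma\ge\delta-\eps/4$.

Let $\mathcal N(T)$ be the counting function, and let $\mathcal M(T)=\sum_{\sigma>\delta-\eps}r_\sigma(e^{\sigma T}-1)/\sigma$. Laplace inversion and a shift of the contour give
\[
 \int_0^T(\mathcal N-\mathcal M)=\frac1{2\pi i}\int_{\Ree s=\delta-\eps/4}\psi(s)\,\frac{e^{sT}}{s^2}\dd s=O\big(e^{(\delta-\eps/4)T}\big).
\]
The function $\mathcal N$ is nondecreasing, and $0\le\mathcal M'(T)\le Ce^{\delta T}$. Taking difference quotients with steps $\pm e^{-\eps T/8}$, we obtain $|\mathcal N(T)-\mathcal M(T)|\le Ce^{(\delta-\eps/8)T}$ for $T\ge1$.
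\end{proof}

\section{Sharpness: the regular tree}\label{sec:sharp}

This section proves Proposition~\ref{prop:sharp} by the classical computation behind Ihara's formula. Let $S$ consist of the free generators and their inverses, and let $q=\#S-1$, so that $\delta=\log q$.

Let $h\colon\Gamma\to\mathbb Z$ be the homomorphism which sends each free generator to $1$. For $z\in\mathbb C$ put $\Sigma_j=\sum_{|g|=j}e^{zh(g)}$. Then $\Sigma_1=(q+1)\cosh z$ and $\Sigma_1^2=\Sigma_2+q+1$. For $j\ge2$ we have $\Sigma_1\Sigma_j=\Sigma_{j+1}+q\Sigma_{j-1}$. Summing these relations gives
\begin{equation}\label{eq:tree}
 \sum_ge^{-s|g|+zh(g)}=\frac{e^s-e^{-s}}{e^s+qe^{-s}-(q+1)\cosh z}.
\end{equation}

For (i) we take the unitary characters, for which $z=i\vartheta$. The poles solve
\[
 2\sqrt q\cosh(s-\delta/2)=(q+1)\cos\vartheta .
\]
When the right-hand side is $2\sqrt q\cos\varphi$, we obtain the poles $\delta/2\pm i\varphi$, and $\varphi>0$ can be arbitrarily small. For $\vartheta=\pi$ we obtain the pole $\delta+i\pi$.

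For (ii) we replace $|g|$ by $|g|+\varsigma h(g)$, with $\varsigma>0$ small. This gives the two orientations of each edge the lengths $1\pm\varsigma$. By \eqref{eq:tree} with $z=i\vartheta-\varsigma s$, the poles now solve
\[
 e^s+qe^{-s}=(q+1)\cosh(\varsigma s-i\vartheta).
\]
For $\vartheta=0$, the largest real solution $\delta_\varsigma$ is simple and close to $\log q$. It is the critical exponent, because the series has positive terms. It continues to a solution $s(\vartheta)$, and at $s=\delta_\varsigma$
\[
 \big(e^s-qe^{-s}-(q+1)\varsigma\sinh(\varsigma s)\big)\,s'(0)=-i(q+1)\sinh(\varsigma s).
\]
Hence $s'(0)$ is imaginary and nonzero, and $s(\vartheta)$ is not real for small $\vartheta\ne0$.\qed

\appendix

\section{Proofs of Lemmas~\ref{lem:shell}, \ref{lem:move} and~\ref{lem:ni}}\label{apx}

\subsection{Proof of Lemma~\ref{lem:shell}}

For (a) it suffices to show that the set $E_t=\{g\in\Gamma_j:w_g(z)\le t\}$ has at most $Ct^\delta$ elements for $t\ge1$, and to sum over dyadic values of $t$. Every $g\in E_t$ satisfies $\rho(g,z)\le te^{r_0-j}$. Fix $g_0\in E_t$, and let $x\in[o,g_0]$ be the point with $|x|=\max(0,j-r_0-\log t)$. Then $\rho(x,g_0)=e^{-|x|}\le te^{r_0-j}$. Hence $\rho(g,x)\le3te^{r_0-j}$ for all $g\in E_t$.

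If $|x|>0$, it follows that $d(g,x)=|g|+|x|+2\log\rho(g,x)\le\log t+C$. If $x=o$, then $d(g,x)\le j+r_0\le\log t+2r_0$. Since $x$ is within distance $r_0$ of the orbit, \eqref{eq:ahlfors} gives $\#E_t\le Ct^\delta$.

For (b), let $x\in[o,z]$ be the point with $|x|=j$, and choose $g$ with $d(g,x)\le r_0$. Then $g\in\Gamma_j$ and $b_g(z)\le b_x(z)+r_0=r_0-j$. Therefore $2\log w_g(z)=b_g(z)+|g|\le2r_0$.\qed

\subsection{Proof of Lemma~\ref{lem:move}}

The group $\Gamma$ fixes no point of $\partial Y$. So for all $z,z'\in\overline Y$ there is $a\in\Gamma$ with $\rho(z',az)>0$. By compactness, $a$ can be taken in a fixed finite set $F_1$, with $\rho(z',az)\ge c_1>0$.

Given $j$, $x$ and $\zeta$, choose $g\in\Gamma_j$ with $w_g(\zeta)\le e^{r_0}$, and then $a\in F_1$ with $\rho(g^{-1},ax)\ge c_1$. Then
\[
 \beta(ga,x)\ge|g|+2\log c_1-|a|,\qquad
 \rho(gax,g)=\frac{e^{-|g|}}{\rho(g^{-1},ax)}\le\frac{e^{-|g|}}{c_1},\qquad
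 \rho(g,\zeta)\le e^{r_0-|g|}.
\]
For large $j$, the set $F=\Gamma_jF_1$ has the required properties.\qed

\subsection{Proof of Lemma~\ref{lem:ni}}

We use the ball model centred at $o$. On the unit sphere, $\rho(\xi,\zeta)=|\xi-\zeta|/2$. Let $E$ be the linear span of $\Lambda-\Lambda$. For $\xi\in\Lambda$ and a unit vector $e\in E$, put
\[
 \Phi(\zeta)=\frac{\zeta\cdot e}{1-\zeta\cdot\xi},\qquad\zeta\in\Lambda\setminus\{\xi\}.
\]
If $e\cdot\xi=0$, then $\Phi$ is not constant. Indeed, $\Phi\equiv k$ would give $\zeta\cdot(e+k\xi)=k$ for all $\zeta\in\Lambda$. The vector $e+k\xi$ would then be orthogonal to $E$, whereas $e\cdot(e+k\xi)=1$. By compactness there is $c>0$ with the following property: whenever $|e\cdot\xi|\le c$, there are $\zeta_1,\zeta_2\in\Lambda$ with $\rho(\zeta_i,\xi)\ge c$ and $|\Phi(\zeta_1)-\Phi(\zeta_2)|\ge c$.

By \eqref{eq:ahlfors} there is $\xi_1\in\Lambda$ with $c'r\le\rho(\xi,\xi_1)\le r$. We take $e=(\xi_1-\xi)/|\xi_1-\xi|$, which satisfies $|e\cdot\xi|\le r$. For small $r$ we may choose $\zeta_1,\zeta_2$ as above, and
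\[
 \log\frac{\rho(\zeta_i,\xi_1)}{\rho(\zeta_i,\xi)}=\tfrac12\log\big(1-|\xi_1-\xi|\Phi(\zeta_i)\big)=-\tfrac12|\xi_1-\xi|\,\Phi(\zeta_i)+O(r^2).
\]
Hence $|[\xi,\xi_1;\zeta_1,\zeta_2]|\ge cc'r/2$ for small $r$.

Ptolemy's inequality gives $|[\xi,\xi';z,z']|\le C\rho(\xi,\xi')\rho(z,z')$ whenever the four factors in the cross ratio are at least $c/2$. If $c_*$ is small, this applies to all cross ratios below, and it gives the upper bound of the lemma. Finally,
\[
 [\xi,\xi';z_1,z_2]=[\xi,\xi_1;\zeta_1,\zeta_2]+[\xi_1,\xi';z_1,z_2]+[\xi,\xi_1;z_1,\zeta_1]+[\xi,\xi_1;\zeta_2,z_2].
\]
The last three terms are at most $Cc_*r$ in absolute value. This gives the lower bound when $c_*$ is small enough.\qed

\end{document}
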